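\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=22mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jt}[1]{\langle #1\rangle}

\begin{document}

\title[Long-time behavior of several rigid bodies]{Long-time behavior of several rigid bodies in a 3D viscous compressible fluid}
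\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider rigid bodies of arbitrary smooth shape moving freely in a viscous compressible fluid that fills $\R^3$. For integrable finite-energy perturbations of the rest state, \textit{of any size}, we prove the following alternative. Either two bodies collide, in finite or infinite time, or all the bodies stop at a finite distance and their velocities obey one and the same law $\frac23(4\pi\mu t)^{-3/2}P+o(t^{-3/2})$. Here $P$ is the total momentum and $\mu$ is the shear viscosity. This is the long-time tail of Alder and Wainwright. The first case does not occur for a single body, for bodies that start far apart, or for small energy. The result holds for weak solutions, whose existence we also prove, with adiabatic exponent $\gamma>3/2$. The density may vanish or be unbounded. The main step is a damping estimate for the energy of a solution relative to its own low-frequency part.
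\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{How a solid comes to rest in a fluid}
A solid set in motion in a viscous fluid hands its momentum over to the fluid and slows down. If the fluid is unbounded, the slowing down is expected to be algebraic. One would like to know the exponent, the coefficient, and whether the solid stops at a finite distance.

Most of the precise answers concern one space dimension. V\'azquez and Zuazua~\cite{VZ03} found the law $t^{-1/2}$ for a point particle in a viscous Burgers fluid. For the barotropic compressible Navier--Stokes equations and small smooth data, Koike proved the bound $O(t^{-3/2})$~\cite{K1} and determined when it is optimal~\cite{K2}.

In three dimensions, the expected answer goes back to the molecular dynamics experiments of Alder and Wainwright~\cite{AW}. One third of the momentum leaves with the sound waves. The other two thirds spread diffusively in a vortex that carries the solid along, and this produces a \textit{long-time tail} of order $t^{-3/2}$. The tail was computed from the linearized equations by Zwanzig and Bixon~\cite{ZB} and by Hauge and Martin-L\"of~\cite{HM}.

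The nonlinear results known to us in the whole space concern a single body in an \textit{incompressible} fluid. After the work of Ervedoza, Hillairet, and Lacave on a disk~\cite{EHL}, Ervedoza, Maity, and Tucsnak~\cite{EMT} proved the upper bound $O(t^{-3/2+\epsilon})$ for a ball and small data. For other shapes, again with small data, see~\cite{Galdi23,MT}. For a \textit{compressible} fluid, Feireisl~\cite{F03} constructed global weak solutions in a bounded container. We know of no earlier decay rate for a free body in an unbounded three-dimensional compressible fluid, even for a ball and small data.

\subsection{Several solids in an unbounded fluid}
With several solids, one must also decide whether they collide and whether they all follow the same law. In one dimension, these questions were studied in~\cite{VZ06} for the Burgers fluid and by Koike~\cite{K3} for the compressible fluid with small data. The latter paper is our starting point. For several bodies in a bounded three-dimensional container, convergence to rest is shown in~\cite{BFRZ}.

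We treat any number of bodies in a three-dimensional compressible fluid, with no restriction on the size of the data. We prove that if the bodies stay apart, then each of them has the velocity
\begin{equation}\label{eq:tail}
 V_i(t)=\frac{2P}{3(4\pi\mu t)^{3/2}}+o(t^{-3/2})\qquad(t\to\infty).
\end{equation}
We also give conditions on the initial data under which they do stay apart.

The Green's function method of~\cite{K3} and the semigroup method of~\cite{EMT} require small regular solutions. For large data we have little more than the energy, and its natural decay rate gives only $V_i=O(t^{-3/4})$. We therefore measure the energy of the solution relative to its own frequencies $|\xi|\le\kappa$. We show that this relative energy is damped at the rate $\kappa^2$. The errors caused by the bodies and by the nonlinearity carry a factor $\kappa^{5/2}$, so the smallness of $\kappa$ replaces the smallness of the data. With $\kappa=t^{-1/5}$, the relative energy at time $t$ is $o(t^{-3})$. This is enough to read off~\eqref{eq:tail} at every instant.

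Several of our tools are borrowed. Frequency splitting for weak solutions is due to Schonbek~\cite{S}. The separation of a small compressible flow into sound waves and a diffusing vortex was analyzed by Hoff and Zumbrun~\cite{HZ}. For the relative energy, see~\cite{FJN} and, in the presence of a body, \cite{KNP}. Energies corrected by an inverse of the divergence were used in bounded domains in~\cite{FZZ,PS}. Test functions made constant on a moving body by a cut-off and a Bogovskii correction appear in~\cite{FRZ}.

We formulate the problem below, state the results in Section~\ref{sec:main}, and prove them in Section~\ref{sec:proofs}.

\subsection{Motion of rigid bodies in a 3D viscous compressible fluid: Formulation}
Let $B_1^0,\dots,B_N^0\subset\R^3$ be closures of bounded domains with smooth connected boundaries. The body $B_i^0$ has a density $\rho_i$, bounded above and below by positive constants, and its center of mass is the origin. At time $t$ it occupies $B_i(t)=h_i(t)+Q_i(t)B_i^0$, where $Q_i(t)\in SO(3)$. Its velocity is $V_i=h_i'$, and its angular velocity $\omega_i$ is defined by $Q_i'Q_i^{-1}x=\omega_i\times x$. We write
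\[
 y_i=Q_i^{-1}(x-h_i),\quad u_i=V_i+\omega_i\times(x-h_i),\quad B(t)=\bigcup_iB_i(t),\quad F(t)=\R^3\setminus B(t).
\]
The fluid has density $\rho$ and velocity $u$. Its pressure and viscous stress are
\[
 p(\rho)=a\rho^\gamma,\qquad \mathbb S(u)=\mu(\nabla u+{}^t\nabla u)+\lambda(\dv u)I_3,
\]
where $a>0$, $\gamma>3/2$, $\mu>0$, and $2\mu+3\lambda\ge0$. We normalize the density at infinity to one. The equations are
\begin{equation}\label{eq:system}
\begin{dcases}
 \partial_t\rho+\dv(\rho u)=0, & x\in F(t),\\
 \partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla p(\rho)=\dv\mathbb S(u), & x\in F(t),\\
 u=u_i, & x\in\partial B_i(t),\\
 \mathsf m_iV_i'=\int_{\partial B_i(t)}(\mathbb S(u)-p(\rho)I_3)n\,dS,\\
 (\mathsf J_i\omega_i)'=\int_{\partial B_i(t)}(x-h_i)\times(\mathbb S(u)-p(\rho)I_3)n\,dS,\\
 (\rho,u)\to(1,0), & |x|\to\infty.
\end{dcases}
\end{equation}
Here $\mathsf m_i$ and $\mathsf J_i(t)$ are the mass and the inertia tensor of the $i$-th body, and the normal $n$ points into the fluid. We always extend $\rho$ and $u$ to $\R^3$ by
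\begin{equation}\label{eq:ext}
 \rho=\rho_i(y_i),\qquad u=u_i\qquad\text{on }B_i(t).
\end{equation}

\section{Main theorems}\label{sec:main}
\subsection{Preliminaries}
Spatial integrals without a domain are over $\R^3$, and $\|\cdot\|_s$ is the norm of $L^s(\R^3)$. Put
\[
 c=\sqrt{p'(1)},\quad \nu=2\mu+\lambda,\quad L=\mu\Delta+(\mu+\lambda)\nabla\dv,\quad \fa(u,\varphi)=\int\mathbb S(u):\nabla\varphi.
\]
Then $\nu>\mu$ and $\fa(u,u)\ge\mu\|\nabla u\|_2^2$. Next, let
\[
 H(\rho|r)=\frac{p(\rho)-p(r)-p'(r)(\rho-r)}{\gamma-1},\qquad H(\rho)=H(\rho|1).
\]
The density perturbation, the momentum, and the energy are
\[
 q=\one_F(\rho-1),\qquad m=\rho u,\qquad E(t)=\frac12\int\rho|u|^2+\int_{F(t)}H(\rho).
\]
We set $d(t)=\min_{i\ne j}\dist(B_i(t),B_j(t))$, with $d\equiv\infty$ if $N=1$. The first zero of $d$ is denoted by $T_c$; if there is none, $T_c=\infty$.

\textit{Finite-energy data} consist of positions $(h_i(0),Q_i(0))$ with $d(0)>0$ and of measurable functions $\rho_0\ge0$ and $u_0$. These functions are of the form~\eqref{eq:ext} on the bodies and have energy $E_0<\infty$. The data are called \textit{integrable} if in addition $q_0,m_0\in L^1(\R^3)$. In that case, the total momentum is
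\[
 P=\int m_0=\int_{F(0)}\rho_0u_0+\sum_{i=1}^N\mathsf m_iV_i(0).
\]

\begin{dfn}\label{dfn:weak}
We call $(\rho,u,h_i,Q_i)$ a \textit{weak solution} of~\eqref{eq:system} if the following hold.
\begin{enumerate}[label=(\roman*)]
\item The functions $h_i,Q_i$ are Lipschitz, the bodies have disjoint interiors, and~\eqref{eq:ext} holds. Moreover, $0\le\rho\in C([0,\infty);L^1_{\rm loc})$, $u\in L^2_{\rm loc}([0,\infty);H^1(\R^3))$, and $\rho,h_i,Q_i$ take their initial values.
\item In the sense of distributions on $\R^3\times(0,\infty)$,
\[
 \partial_t\beta(\rho)+\dv(\beta(\rho)u)=(\beta(\rho)-\rho\beta'(\rho))\dv u
\]
for $\beta(s)=s$ and for every $\beta\in C^1([0,\infty))$ that is constant for large $s$.
\item If $\varphi\in C_c^\infty(\R^3\times[0,\infty))$ and $\nabla\varphi+{}^t\nabla\varphi=0$ near $\{(x,t):x\in B(t)\}$, then
\[
 \int_0^\infty\Big[\int m\cdot(\partial_t\varphi+u\cdot\nabla\varphi)+\int_Fp(\rho)\dv\varphi-\fa(u,\varphi)\Big]dt=-\int m_0\cdot\varphi(\cdot,0).
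\]
\item $E(t)+\int_0^t\fa(u,u)\,ds\le E_0$ for a.e.\ $t>0$.
\end{enumerate}
A weak solution is \textit{admissible} if there is a function $\eta$ with $0\le\eta(t)\le e^{-t}$ such that
\begin{equation}\label{eq:adm}
 \frac{d}{dt}(E+\eta)+\fa(u,u)\le0\quad\text{in }\mathcal D'(0,T_c).
\end{equation}
\end{dfn}

Conditions (i)--(iv) are the usual ones~\cite{F03,FRZ}. With $\eta=0$, \eqref{eq:adm} is the usual energy inequality in differential form. Allowing the small defect $\eta$ lets us prove existence in the whole space for all $\gamma>3/2$. The functions $V_i$ and $\omega_i$ have continuous representatives on $[0,T_c)$ by Lemma~\ref{lem:cont}, and we always use these.

\subsection{Decay estimates and the long-time behavior of the bodies}

\begin{thm}\label{thm:exist}
For all finite-energy data, \eqref{eq:system} has an admissible weak solution.
\end{thm}

The next two theorems are the main results. They apply to every admissible weak solution. All constants may depend on $a,\gamma,\mu,\lambda$ and on the reference bodies $(B_i^0,\rho_i)$.

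\begin{thm}\label{thm:decay}
For all $K,d_*>0$ there is $C=C(K,d_*)$ with the following property. Suppose that an admissible weak solution satisfies
\begin{equation}\label{eq:K}
 E_0+\|q_0\|_1+\|m_0\|_1\le K
\end{equation}
and that $d(t)\ge d_*$ on an interval $[0,T_*)$, where $T_*\le\infty$. Then
\[
 \sum_{i=1}^N\big(|V_i(t)|+|\omega_i(t)|\big)\le C(t+1)^{-3/2}\qquad(0\le t<T_*).
\]
The same bound holds for $E(t)$ at a.e.\ $t<T_*$.
\end{thm}

\begin{thm}\label{thm:tail}
Consider an admissible weak solution with integrable data such that
\begin{equation}\label{eq:apart}
 \inf_{t\ge0}d(t)>0.
\end{equation}
Then~\eqref{eq:tail} holds for $i=1,\dots,N$, and
\[
 |V_i(t)-V_j(t)|+|\omega_i(t)|=O(t^{-8/5})\qquad(1\le i,j\le N).
\]
If $|x|^{1/5}(|q_0|+|m_0|)\in L^1$, then the remainder in~\eqref{eq:tail} is also $O(t^{-8/5})$.
\end{thm}

Theorem~\ref{thm:decay} allows us to verify~\eqref{eq:apart} from the initial data.

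\begin{cor}\label{cor:apart}
Let $K,d_*>0$ be arbitrary and assume~\eqref{eq:K}. There is $C_1=C_1(K,d_*)$ such that, if
\[
 d(0)>d_*+C_1E_0^{1/6},
\]
then every admissible weak solution satisfies $d(t)>d_*$ for all $t\ge0$. In particular, the conclusions of Theorem~\ref{thm:tail} hold in each of the following cases:
\begin{enumerate}[label=(\alph*)]
\item $N=1$;
\item $d(0)$ is sufficiently large in terms of $K$;
\item $E_0$ is sufficiently small in terms of $K$ and $d(0)$.
\end{enumerate}
\end{cor}

Integrating Theorem~\ref{thm:tail} in time gives the final positions.

\begin{cor}\label{cor:stop}
Under the assumptions of Theorem~\ref{thm:tail}, the bodies converge to pairwise disjoint final positions $(h_i^\infty,Q_i^\infty)$, and
\[
 h_i(t)=h_i^\infty-\frac{P}{6(\pi\mu)^{3/2}}\,t^{-1/2}+o(t^{-1/2}),\qquad Q_i(t)=Q_i^\infty+O(t^{-3/5}).
\]
The bound $V_i(t)=O(t^{-3/2})$ is optimal if and only if $P\ne0$.
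\end{cor}

\subsection{Discussion}
\subsubsection{Universality of the tail}
The leading term in~\eqref{eq:tail} depends only on $P$ and $\mu$. It is exactly linear in $P$, however violent the initial motion is. For example, give a single body an arbitrary velocity $V(0)$ in a fluid at rest. Then, whatever its shape,
\[
 V(t)=\tfrac23\,\mathsf m_1(4\pi\mu t)^{-3/2}V(0)+O(t^{-8/5}),
\]
as the linearized theory predicts.

The exponent agrees with the one in~\cite{K2,K3}, but the mechanism is different. In one dimension there is no vortex. The tail there comes from a quadratic interaction of sound waves, and it requires both the excess mass and the total momentum to be nonzero. In three dimensions the excess mass plays no role at leading order.

\subsubsection{Collisions}
In one dimension, an upper bound for the density keeps the particles apart~\cite{K3}. In three dimensions the fluid can escape from the gap, and we argue instead that each body travels only a bounded distance. When $N\ge2$, the energy is large, and the bodies start close together, we do not decide whether~\eqref{eq:apart} can fail. We also make no claim that the exponent $8/5$ in the remainders is optimal.

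\section{Proofs}\label{sec:proofs}
Theorems~\ref{thm:decay} and~\ref{thm:tail} are proved in three steps. We derive an integral equation for the low frequencies (Section~\ref{sec:low}), prove a damping estimate for the rest of the solution (Section~\ref{sec:high}), and combine the two (Section~\ref{sec:nonlinear}). Theorem~\ref{thm:exist} is proved independently in Section~\ref{sec:exist}.

In Sections~\ref{sec:low}--\ref{sec:nonlinear} we fix a solution as in Theorem~\ref{thm:decay} and work on $[0,T_*)$. The constants in $\lesssim$ may depend on $K$ and $d_*$. They do not depend on $t$, $T_*$, the positions of the bodies, or the parameter $\kappa$ introduced below. Estimates hold for a.e.\ $t$, and time derivatives are taken in the sense of distributions. We write
\[
 \D=\partial_t+u\cdot\nabla,\qquad \|\phi\|_{2,s}=\|\phi\|_2+\|\phi\|_s,\qquad \|\phi\|_\rho=\Big(\int\rho|\phi|^2\Big)^{1/2}.
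\]
Note that $|V_i|+|\omega_i|\lesssim E_0^{1/2}\lesssim1$.

\subsection{Integral equations}\label{sec:low}
Uniformly for $3/4\le r\le5/4$, we have
\begin{equation}\label{eq:H}
 H(\rho|r)\simeq|\rho-r|^2\quad(0\le\rho\le2),\qquad H(\rho|r)\simeq\rho^\gamma\quad(\rho>2).
\end{equation}
The following lemma replaces pointwise bounds on the density.

\begin{lem}\label{lem:elem}
The set $\Sigma=B\cup\{\rho<1/2\}$ has measure $|\Sigma|\lesssim1$, and for $\phi\in H^1$,
\begin{gather}
 \|\phi\|_\rho\lesssim\|\phi\|_{2,6},\label{eq:e1}\\
 \|(\rho-1)\phi\|_1\lesssim E^{1/2}\|\phi\|_\rho+\int_\Sigma|\phi|\lesssim\|\phi\|_\rho+\|\nabla\phi\|_2.\label{eq:e2}
\end{gather}
If $3/4\le r(x)\le5/4$ and $\int_FH(\rho|r)\lesssim1$, then for $\phi\in L^2\cap L^\infty$,
\begin{equation}\label{eq:e3}
 \int_F\big(|\rho-r|+|p(\rho)-p(r)|\big)|\phi|\lesssim\Big(\int_FH(\rho|r)\Big)^{1/2}\|\phi\|_{2,\infty}.
\end{equation}
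\end{lem}

\begin{proof}
By~\eqref{eq:H}, the energy bounds $|\Sigma|$ and the norm of $\rho\one_{\{\rho>2\}}$ in $L^1\cap L^\gamma\subset L^{3/2}$. H\"older's inequality then gives~\eqref{eq:e1}. Outside $\Sigma$ we have $(\rho-1)^2/\rho\lesssim H(\rho)$, which together with Sobolev's inequality gives~\eqref{eq:e2}. For~\eqref{eq:e3}, use $\|\phi\|_2$ on $\{\rho\le2\}$ and $\|\phi\|_\infty$ on $\{\rho>2\}$.
\end{proof}

We now put the equations in the form in which they will be used. The function $\one_B\beta(\rho)$ is transported rigidly. Subtracting its equation from (ii) gives
\begin{equation}\label{eq:ren}
 \partial_t(\one_F\beta(\rho))+\dv(\one_F\beta(\rho)u)=\one_F(\beta(\rho)-\rho\beta'(\rho))\dv u\quad\text{in }\R^3\times(0,T_*).
\end{equation}
Let $\cT$ be the set of vector fields $\varphi\in W^{1,1}_{\rm loc}([0,T_*);H^3)$ such that, for some $\epsilon>0$ and all $t$, $\varphi(\cdot,t)$ is constant on the $\epsilon$-neighborhood of each $B_i(t)$. For $\varphi,\psi\in\cT$,
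\begin{align}
 \frac{d}{dt}\int m\cdot\varphi&=\int m\cdot\D\varphi+\int_F(p(\rho)-p(1))\dv\varphi-\fa(u,\varphi),\label{eq:mom}\\
 \frac{d}{dt}\int\rho\,\varphi\cdot\psi&=\int\rho\,\D(\varphi\cdot\psi).\label{eq:mass}
\end{align}
To see this, mollify in $(x,t)$ and cut off at infinity; both operations keep a field constant near the bodies. One can pass to the limit because $\rho-1$, $m$, $\rho u\otimes u$, and $\one_F(p(\rho)-p(1))$ are bounded in $L^1+L^2$, and $H^3\subset W^{1,\infty}$.

Fix $\delta<d_*/3$ so small that the collars $\Omega_i^0=\{0<\dist(y,B_i^0)<\delta\}$ are smooth connected domains. Choose $\chi_i^0\in C_c^\infty(B_i^0\cup\Omega_i^0)$ with $0\le\chi_i^0\le1$ and $\chi_i^0=1$ near $B_i^0$. Let
\[
 \chi_i=\chi_i^0(y_i),\quad\chi=\sum_i\chi_i,\quad\Omega_i(t)=h_i+Q_i\Omega_i^0,\quad\cN(t)=B(t)\cup\bigcup_i\Omega_i(t).
\]
The time-dependent operator
\[
 \cR\phi=\phi-\sum_i\chi_i\,\big(\phi-\phi(h_i)\big)
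\]
makes a function constant near each body. We use the Fourier transform $\hat\phi(\xi)=\int e^{-\mathrm ix\cdot\xi}\phi\,dx$ and write $[\phi]=\||\xi|\hat\phi\|_1$. Suppose that $\phi\in L^2$ is independent of $t$ and that $\hat\phi$ is supported in $\{|\xi|\le1\}$. Then $\cR\phi-\phi$ is supported in $\cN$, and
\begin{equation}\label{eq:R}
 \|\cR\phi\|_\infty\le\|\phi\|_\infty,\qquad\|\cR\phi-\phi\|_{W^{2,\infty}}+\|\partial_t(\cR\phi)\|_\infty\lesssim\|\nabla\phi\|_{W^{1,\infty}}\lesssim[\phi].
\end{equation}

Define $\tilde m$ by $\langle\tilde m,\phi\rangle=\int m\cdot\cR\phi$, that is,
\[
 \tilde m=(1-\chi)m+\sum_i\Big(\int\chi_im\Big)\delta_{h_i},
\]
and set $U=(q,\tilde m)$. Thus each body, together with some of the fluid around it, is replaced by a point particle with the same momentum. By Lemma~\ref{lem:elem}, $|\langle U,\phi\rangle|\lesssim\|\phi\|_{2,\infty}$, and hence
\begin{equation}\label{eq:Ubound}
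 \|\hat U(\cdot,t)\|_{L^2(|\xi|\le1)}\lesssim1.
\end{equation}
The initial value $U_0$ is a finite measure. Therefore $\hat U_0$ is continuous, $|\hat U_0|\lesssim1$, and $\hat U_0(0)=(\int q_0,P)$.

Let $\hat G(\xi,t)$ be the Fourier transform of the fundamental solution of the left-hand side of
\begin{equation}\label{eq:lin}
 \partial_tq+\dv\tilde m=g_0,\qquad\partial_t\tilde m+c^2\nabla q-L\tilde m=g_1.
\end{equation}
Write $k=|\xi|$ and assume $0<k\le c/\nu$. The matrix $\hat G$ multiplies the component of the momentum orthogonal to $\xi$ by $e^{-\mu k^2t}$. On the density and the component along $\xi/k$, it acts as
\begin{equation}\label{eq:G}
 e^{-\nu k^2t/2}\left[\cos(\vartheta t)I_2+\frac{\sin(\vartheta t)}{\vartheta}
 \begin{pmatrix}\nu k^2/2&-\mathrm ik\\-\mathrm ic^2k&-\nu k^2/2\end{pmatrix}\right],\quad\vartheta=k\sqrt{c^2-\frac{\nu^2k^2}{4}}.
\end{equation}
In particular,
\begin{equation}\label{eq:Gbound}
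 |\hat G(\xi,t)|\lesssim e^{-\mu|\xi|^2t/2}\qquad(|\xi|\le c/\nu).
\end{equation}

\begin{prop}\label{prop:low}
On the frequencies $|\xi|\le1$, the pair $U$ solves~\eqref{eq:lin} with a source $g=(g_0,g_1)$ such that
\begin{equation}\label{eq:g}
 |\hat g(\xi,t)|\lesssim|\xi|f_0(t),\qquad f_0\coloneqq E+\|(\rho-1)u\|_1+\int_{\cN}(|q|+|m|).
\end{equation}
Consequently,
\begin{equation}\label{eq:Duhamel}
 \hat U(\xi,t)=\hat G(\xi,t)\hat U_0(\xi)+\int_0^t\hat G(\xi,t-s)\hat g(\xi,s)\,ds\qquad(|\xi|\le1).
\end{equation}
\end{prop}

\begin{proof}
Let $\phi$ be a scalar or vector function as in~\eqref{eq:R}. Equation~\eqref{eq:ren} with $\beta(s)=s-1$ reads $\partial_tq+\dv(m-\one_B(\rho-1)u)=0$. Hence
\[
 \langle g_0,\phi\rangle=\int m\cdot(\nabla\phi-\cR\nabla\phi)-\int_B(\rho-1)u\cdot\nabla\phi.
\]
Next, use~\eqref{eq:mom} with $\varphi=\cR\phi$. Since $-\fa(u,\varphi)=\int u\cdot L\varphi$, we get
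\begin{align*}
 \langle g_1,\phi\rangle={}&\int\rho u\otimes u:\nabla\varphi+(\gamma-1)\int_FH(\rho)\dv\varphi+\int(1-\rho)u\cdot L\varphi\\
 &+c^2\int q\dv(\varphi-\phi)+\int m\cdot(\partial_t\varphi+L\varphi-\cR L\phi).
\end{align*}
The integrands in the last line are supported in $\cN$. By~\eqref{eq:R}, $|\langle g,\phi\rangle|\lesssim f_0[\phi]$, and~\eqref{eq:g} follows by duality. By~\eqref{eq:e2}, $f_0\lesssim1+\|\nabla u\|_2$, which is locally square integrable in time. So we may apply Duhamel's formula.
\end{proof}

\subsection{Damping of the high frequencies}\label{sec:high}
Let $0<\kappa\le\min(1,c/\nu)$, and let $\Pi$ be the Fourier multiplier $\one_{\{|\xi|\le\kappa\}}$. Define
\[
 W=(\sigma,v)=\Pi U,\qquad A=\|\hat W\|_1,\qquad A_1=[W],\qquad S=\|W\|_2^2+A.
\]
By Proposition~\ref{prop:low}, $W\in H^1_{\rm loc}([0,T_*);H^l)$ for every $l$. By~\eqref{eq:Ubound},
\begin{equation}\label{eq:Wsmall}
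 \|W\|_2\lesssim1,\qquad\|W\|_\infty\le A\lesssim\kappa^{3/2},\qquad A_1\le\kappa A.
\end{equation}
From now on, $\kappa$ is so small that $A\le1/4$. We compare the solution with the smooth pair $(r,w)=(1+\sigma,\cR v)$, and we set
\[
 z=u-w,\qquad\cE=\frac12\int\rho|z|^2+\int_FH(\rho|r).
\]
Note that $w\in\cT$. By~\eqref{eq:R},
\begin{equation}\label{eq:w}
 \|(\sigma,w)\|_{2,\infty}\lesssim\|W\|_2,\qquad\|w\|_\infty\le A,\qquad\|\nabla(\sigma,w)\|_{W^{1,\infty}}\lesssim A_1.
\end{equation}
Here is the central estimate of the paper.

\begin{prop}\label{prop:high}
There are $\kappa_1,\alpha\in(0,1/2)$, depending on $K$ and $d_*$, such that for $0<\kappa\le\kappa_1$,
\begin{multline}\label{eq:high}
 \cE(t)+\int_0^te^{-\alpha\kappa^2(t-s)}\|\nabla z(s)\|_2^2\,ds\\
 \lesssim e^{-\alpha\kappa^2t}+\int_0^te^{-\alpha\kappa^2(t-s)}\big(\kappa^{-2}A_1^2+\kappa^3S^2\big)(s)\,ds.
\end{multline}
\end{prop}

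The proof requires four lemmas. We measure the errors by
\[
 f=S+\cE^{1/2}+\|\nabla z\|_2,\qquad\Theta=A_1+\kappa^{5/2}f,\qquad Y=\kappa^{-1}\|\nabla z\|_2+\kappa^{-2}\Theta.
\]
Observe that $\kappa^{1/2}f\le Y$. The residuals of $(r,w)$ are
\[
 R_0=\partial_tr+\dv(rw),\qquad\Xi=\rho\D w+\nabla p(r)-Lw.
\]

\begin{lem}\label{lem:compare}
We have
\begin{gather}
 \cE\lesssim1,\qquad E\lesssim\cE+\|W\|_2^2,\qquad f_0\lesssim f,\label{eq:c1}\\
 |V_i-v(h_i)|+|\omega_i|\lesssim\min(\cE^{1/2},\|\nabla z\|_2),\label{eq:c2}\\
 \|z\|_\rho\lesssim\|z\|_{2,6}\lesssim Y,\label{eq:c3}\\
 \|R_0\|_{2,\infty}\lesssim\Theta,\qquad\Big|\int\Xi\cdot\phi\Big|\lesssim\Theta\,(\|\phi\|_\rho+\|\nabla\phi\|_2)\quad(\phi\in H^1).\label{eq:c4}
\end{gather}
\end{lem}

\begin{proof}
By~\eqref{eq:H}, $H(\rho|r)\lesssim H(\rho)+\sigma^2$ and $H(\rho)\lesssim H(\rho|r)+\sigma^2$. Also, $\|w\|_\rho\lesssim\|W\|_2$. This gives the first two bounds in~\eqref{eq:c1}. Now write $u=z+w$ and $q=\one_F(\rho-r+\sigma)$. Lemma~\ref{lem:elem} yields
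\[
 \|(\rho-1)u\|_1\lesssim E+\|\nabla z\|_2+A,\qquad\int_\cN(|q|+|m|)\lesssim\cE^{1/2}+A,
\]
so $f_0\lesssim f$.

On $B_i$ we have $z=V_i-v(h_i)+\omega_i\times(x-h_i)$. The left-hand side of~\eqref{eq:c2} is therefore comparable to $\|z\|_{L^2(B_i)}$, which proves~\eqref{eq:c2}.

Since $\Pi\tilde m=\Pi v$, we have
\[
 \Pi z=\Pi\big((1-\rho)u+(m-\tilde m)+(v-w)\big).
\]
The measure in parentheses has total variation $\lesssim f_0+A\lesssim f$. Hence $\|\Pi z\|_2\lesssim\kappa^{3/2}f$. Together with $\|(1-\Pi)z\|_2\le\kappa^{-1}\|\nabla z\|_2$ and~\eqref{eq:e1}, this proves~\eqref{eq:c3}.

Finally, let $R_1=\partial_tw+w\cdot\nabla w+\nabla p(r)-Lw$. By~\eqref{eq:lin},
\begin{align*}
 R_0&=\Pi g_0+\dv(w-v)+\dv(\sigma w),\\
 R_1&=\Pi g_1+(\partial_t-L)(w-v)+w\cdot\nabla w+(p'(r)-c^2)\nabla\sigma.
\end{align*}
From~\eqref{eq:g} and~\eqref{eq:lin} we get $\|\Pi g\|_{2,\infty}\lesssim\kappa^{5/2}f$ and $[\partial_tv]\lesssim\Theta$. The terms containing $w-v$ are supported in $\cN$, and by~\eqref{eq:R} they are bounded by $C([v]+[\partial_tv])$. The quadratic terms are $O(A_1)$ in $L^2\cap L^\infty$ by~\eqref{eq:w}. Thus $\|R_0\|_{2,\infty}+\|R_1\|_{2,\infty}\lesssim\Theta$. The bound for $\Xi$ follows from
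\[
 \Xi=\rho(R_1+z\cdot\nabla w)+(1-\rho)(\nabla p(r)-Lw)
\]
together with~\eqref{eq:e1}, \eqref{eq:e2}, and $\|z\|_\rho\lesssim1$.
\end{proof}

\begin{lem}\label{lem:rel}
We have
\[
 \frac{d}{dt}(\cE+\eta)+\mu\|\nabla z\|_2^2\le C\Theta\,(\cE^{1/2}+\|\nabla z\|_2).
\]
\end{lem}

\begin{proof}
We use the identities $rH''(r)=p'(r)$ and
\[
 \cE=E-\int m\cdot w+\frac12\int\rho|w|^2+\int_F\Phi,\qquad\Phi=p(r)-p(1)-\rho H'(r).
\]
On $F$ we have $|\Phi|\lesssim\sigma^2+|q||\sigma|$, so $\Phi$ and $\Phi u$ are integrable. Equation~\eqref{eq:ren}, with $\beta=1$ and with $\beta(s)=s$, therefore gives
\[
 \frac{d}{dt}\int_F\Phi=\int_F(r-\rho)H''(r)\D r+\int_F(p(r)-p(1))\dv u.
\]
Here $\D r=R_0+z\cdot\nabla r-r\dv w$. Since $\dv z=0$ on $B$, the last integral equals
\[
 \int_F(p(r)-p(1))\dv w-\int\nabla p(r)\cdot z.
\]
We combine this with~\eqref{eq:adm}, and with~\eqref{eq:mom} and~\eqref{eq:mass} for $\varphi=\psi=w$. The result is
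\begin{multline*}
 \frac{d}{dt}(\cE+\eta)+\fa(z,z)\le-\int\Xi\cdot z-(\gamma-1)\int_FH(\rho|r)\dv w\\
 -\int_F(\rho-r)H''(r)(R_0+z\cdot\nabla r).
\end{multline*}
The terms with $\Xi$ and $R_0$ are estimated by~\eqref{eq:c4} and~\eqref{eq:e3}. The term with $\dv w$ is $\lesssim A_1\cE\lesssim A_1\cE^{1/2}$. For the remaining term, note that $|\rho-r|\le2|\rho-1|+\rho|\sigma|$. By~\eqref{eq:e1} and~\eqref{eq:e2}, this term is $\lesssim A_1(\cE^{1/2}+\|\nabla z\|_2)$.
\end{proof}

Lemma~\ref{lem:rel} contains no damping of the density. To obtain it, we need an approximate inverse of the divergence that vanishes on the moving bodies.

We recall the properties of the Bogovskii operator~\cite[Section~III.3]{Galdi}, \cite{GHH}. Fix $\theta_i^0\in C_c^\infty(\Omega_i^0)$ with integral one. There is a linear operator $\cB_i^0$, bounded from $W_0^{l,s}(\Omega_i^0)$ to $W_0^{l+1,s}(\Omega_i^0)$ for all integers $l\ge0$ and $1<s<\infty$, such that
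\[
 \dv\cB_i^0k=k-\theta_i^0\int k,\qquad\|\cB_i^0\dv\phi\|_6\le C\|\phi\|_6\quad(\phi\in H_0^1(\Omega_i^0)).
\]
Functions supported in a fixed compact subset of $\Omega_i^0$ are mapped to functions supported in another fixed compact subset. We move this operator with the body by setting
\[
 \cB_ik=Q_i\big(\cB_i^0[k(h_i+Q_i\,\cdot)]\big)(y_i),
\]
extended by zero outside $\Omega_i(t)$. For $b\in L^2$ vanishing on $B(t)$, define
\[
 \psi=\nabla\Delta^{-1}(1-\Pi)b,\qquad k_i=\chi_ib+\nabla\chi_i\cdot\psi,\qquad\cK b=(1-\chi)\psi+\sum_i\cB_ik_i.
\]

\begin{lem}\label{lem:K}
For each fixed $s\in[2,\infty)$,
\begin{equation}\label{eq:K1}
 \|\cK b\|_2\lesssim\kappa^{-1}\|b\|_2,\quad\|\nabla\cK b\|_s\lesssim\|b\|_{2,s},\quad\|\dv\cK b-b\|_{2,\infty}\lesssim\|\Pi b\|_2.
\end{equation}
Suppose in addition that $b\in H^1_{\rm loc}([0,T_*);H^4)$ vanishes within a fixed positive distance of $B(t)$, and let $\Gamma=\partial_tb+\dv(bu)$. Then $\cK b$ belongs to $\cT$, vanishes near the bodies, and satisfies
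\begin{equation}\label{eq:K2}
 \|\partial_t(\cK b)\|_{2,6}\lesssim\kappa^{-1}\|\Gamma\|_2+\|bu\|_{2,6}+\sum_i(|V_i|+|\omega_i|)\|b\|_{2,6}.
\end{equation}
\end{lem}

\begin{proof}
We have $\|\Pi b\|_{2,\infty}\lesssim\|\Pi b\|_2\le\|b\|_2$. Plancherel's theorem and the Calder\'on--Zygmund and Sobolev inequalities therefore give
\[
 \|\psi\|_2\le\kappa^{-1}\|b\|_2,\qquad\|\psi\|_6\lesssim\|b\|_2,\qquad\|\nabla\psi\|_s+\|\psi\|_{L^s(\cN)}+\|k_i\|_s\lesssim\|b\|_{2,s}.
\]
This proves the first two bounds in~\eqref{eq:K1}. Since $\dv\psi=b-\Pi b$, we have $\int k_i=\int\chi_i\Pi b$, and so
\[
 \dv\cK b=b-(1-\chi)\Pi b-\sum_i\theta_i^0(y_i)\int\chi_i\Pi b.
\]
This proves the third bound. The assertions on regularity and support follow from the properties of $\cB_i^0$.

Let $\Lambda$ be the right-hand side of~\eqref{eq:K2}. From
\[
 \partial_t\psi=\nabla\Delta^{-1}(1-\Pi)(\Gamma-\dv(bu))
\]
we get $\|\partial_t\psi\|_{2,6}\lesssim\Lambda$. Since $|\partial_t\chi_i|\lesssim(|V_i|+|\omega_i|)\one_\cN$, the same bound holds for $\partial_t((1-\chi)\psi)$.

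To treat $\cB_ik_i$, let $\D_i=\partial_t+u_i\cdot\nabla$. Then $\D_iy_i=0$, and therefore
\begin{align*}
 \partial_t(\cB_ik_i)&=\omega_i\times\cB_ik_i-u_i\cdot\nabla\cB_ik_i+\cB_i\D_ik_i,\\
 \D_ik_i&=-\dv\big(\chi_ib(u-u_i)\big)\\
 &\quad+\chi_i\Gamma+b(u-u_i)\cdot\nabla\chi_i+(\omega_i\times\nabla\chi_i)\cdot\psi+\nabla\chi_i\cdot\D_i\psi.
\end{align*}
The first two terms of $\partial_t(\cB_ik_i)$ are $O(\Lambda)$ in $L^6$. The field $\chi_ib(u-u_i)$ belongs to $H^1_0(\Omega_i(t))$ and is $O(\Lambda)$ in $L^6$. The last line is $O(\Lambda)$ in $L^2$, and $\cB_i$ maps $L^2$ into $H_0^1\subset L^6$. Thus $\|\partial_t(\cB_ik_i)\|_6\lesssim\Lambda$. This function is supported in $\Omega_i(t)$, so the $L^2$ bound follows as well.
\end{proof}

\begin{lem}\label{lem:cross}
There are a constant $\alpha_1>0$, independent of $\kappa$, and a function $I(t)$ such that
\[
 |I|\lesssim\kappa^{-1}\cE,\qquad\frac{dI}{dt}\ge\alpha_1\cE-CY^2.
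\]
\end{lem}

\begin{proof}
Fix a smooth concave nondecreasing function $\beta$ such that $\beta(s)=s$ on $[0,2]$ and $\beta$ is constant on $[3,\infty)$. Set
\[
 b=\one_F(\beta(\rho)-r),\qquad I=\int\rho z\cdot\cK b.
\]
By~\eqref{eq:H},
\begin{equation}\label{eq:b}
 \|b\|_\infty\lesssim1,\quad\|b\|_2\lesssim\cE^{1/2},\quad\|b\|_{2,6}\lesssim\cE^{1/6},\quad(p(\rho)-p(r))b\gtrsim H(\rho|r)\ \text{on }F.
\end{equation}
The bound for $|I|$ follows from~\eqref{eq:e1} and~\eqref{eq:K1}.

\textit{Further bounds on $b$.} We have
\[
 b=(q-\sigma)+\one_B\sigma+\one_F(\beta(\rho)-\rho).
\]
The first term is annihilated by $\Pi$, and the other two have $L^1$ norm $\lesssim A+E\lesssim f$. Also, $A^{2/3}\cE^{1/6}\le f$, and $A^{1/3}\lesssim\kappa^{1/2}$ by~\eqref{eq:Wsmall}. Hence
\begin{equation}\label{eq:b2}
 \|\Pi b\|_2\lesssim\kappa^{3/2}f\le Y,\qquad A\|b\|_{2,6}\lesssim\kappa^{1/2}f\le Y.
\end{equation}
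By~\eqref{eq:ren},
\[
 \partial_tb+\dv(bu)=\Gamma\coloneqq\one_F\big[(\beta(\rho)-\rho\beta'(\rho))\dv u-R_0-\dv(rz)\big].
\]
The function $\beta(\rho)-\rho\beta'(\rho)$ is bounded and vanishes outside $\{\rho>2\}$, a set of bounded measure. Moreover, $\|z\cdot\nabla r\|_2\le\|z\|_6\|\nabla\sigma\|_3\lesssim\|\nabla z\|_2$. Therefore
\begin{equation}\label{eq:Gamma}
 \kappa^{-1}\|\Gamma\|_2\lesssim\kappa^{-1}(\|\nabla z\|_2+\Theta)\le Y.
\end{equation}

\textit{Regularization.} Let $\zeta_\epsilon=\zeta(\dist(x,B(t))/\epsilon)$, where $\zeta$ is smooth, $0\le\zeta\le1$, $\zeta=0$ on $[0,2]$, and $\zeta=1$ on $[3,\infty)$. Then
\[
 \partial_t(\zeta_\epsilon b)+\dv(\zeta_\epsilon bu)=\zeta_\epsilon\Gamma+b\,\D\zeta_\epsilon.
\]
Near $B_i$ we have $\D\zeta_\epsilon=(u-u_i)\cdot\nabla\zeta_\epsilon$. As $u-u_i$ vanishes on $B_i$, Hardy's inequality shows that $\D\zeta_\epsilon\to0$ in $L^2_{\rm loc}([0,T_*);L^2)$.

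Next, mollify $\zeta_\epsilon b$ in $x$ at a scale smaller than $\epsilon$. Since $b$ is bounded in $L^2\cap L^\infty$ and $u\in L^2_{\rm loc}H^1$, the DiPerna--Lions commutator~\cite{DL} tends to zero in the same space as this scale tends to zero. A diagonal choice gives functions $b_j$ that satisfy the assumptions of the second part of Lemma~\ref{lem:K} and have these properties:
\begin{itemize}
\item $\|b_j\|_s\le\|b\|_s$ for $2\le s\le\infty$;
\item $b_j\to b$ in $L^2(\R^3)$ and a.e.\ in $x$, for a.e.\ $t$;
\item $\Gamma_j\coloneqq\partial_tb_j+\dv(b_ju)\to\Gamma$ in $L^2_{\rm loc}([0,T_*);L^2)$.
\end{itemize}
In particular, for fixed $\kappa$,
\[
 Y_j\coloneqq Y+\kappa^{-1}\|\Gamma_j-\Gamma\|_2+\|b_j-b\|_2\to Y\quad\text{in }L^2_{\rm loc}([0,T_*)).
\]

\textit{Testing the equation.} Let $\varphi=\cK b_j$. Subtracting~\eqref{eq:mass} with $\psi=w$ from~\eqref{eq:mom}, we obtain
\[
 \frac{d}{dt}\int\rho z\cdot\varphi=\int_F(p(\rho)-p(r))\dv\varphi-\fa(z,\varphi)-\int\Xi\cdot\varphi+\int\rho z\cdot\D\varphi.
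\]
By~\eqref{eq:e3}, \eqref{eq:K1}, and~\eqref{eq:b2}, replacing $\dv\varphi$ by $b_j$ in the first term costs at most $C\cE^{1/2}Y_j$. By~\eqref{eq:K1} and~\eqref{eq:c4}, the next two terms are bounded by
\[
 C(\|\nabla z\|_2+\kappa^{-1}\Theta)\cE^{1/2}\le CY\cE^{1/2}.
\]
For the last term, write $\D\varphi=\partial_t\varphi+w\cdot\nabla\varphi+z\cdot\nabla\varphi$. We have $\|b_ju\|_{2,6}\lesssim\|z\|_{2,6}+A\|b\|_{2,6}$, and $|V_i|+|\omega_i|\lesssim\|\nabla z\|_2+A$ by~\eqref{eq:c2}. So Lemma~\ref{lem:K}, \eqref{eq:c3}, \eqref{eq:b2}, and~\eqref{eq:Gamma} give
\[
 \|\partial_t\varphi+w\cdot\nabla\varphi\|_{2,6}\lesssim Y_j.
\]
By~\eqref{eq:e1} and~\eqref{eq:c3}, these two parts contribute at most $CYY_j$. For the third part, define $s$ by $1/s=2/3-1/\min(\gamma,2)$. Then $6\le s<\infty$ because $\gamma>3/2$. Splitting at $\rho=2$, we get
\[
 \int\rho|z|^2|\nabla\varphi|\lesssim\|z\|_4^2\|\nabla\varphi\|_2+\|z\|_6^2\|\nabla\varphi\|_s\lesssim Y^2.
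\]

Now let $j\to\infty$. The function $\one_F(p(\rho)-p(r))$ is bounded in $L^1+L^2$, so the pressure term converges by dominated convergence. We conclude that
\[
 \frac{dI}{dt}\ge\int_F(p(\rho)-p(r))b-CY\cE^{1/2}-CY^2.
\]
By~\eqref{eq:c3}, $\cE\le\int_FH(\rho|r)+CY^2$. The lemma now follows from~\eqref{eq:b} and Young's inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:high}]
Let $\mathcal F=\cE+\eta-\epsilon\kappa^2I$. We have $\kappa^2Y^2\le2\|\nabla z\|_2^2+2\kappa^{-2}\Theta^2$. So we can fix a small $\epsilon>0$, independent of $\kappa$, such that $\cE/2\le\mathcal F\le2\cE+\eta$ and such that Lemmas~\ref{lem:rel} and~\ref{lem:cross} give
\begin{align*}
 \frac{d\mathcal F}{dt}+\frac\mu2\|\nabla z\|_2^2+\frac{\epsilon\alpha_1}2\kappa^2\cE&\le C\kappa^{-2}\Theta^2\\
 &\le C\big(\kappa^{-2}A_1^2+\kappa^3S^2\big)+C\kappa^3\big(\cE+\|\nabla z\|_2^2\big).
\end{align*}
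If $\kappa_1$ is small, the last term is absorbed by the left-hand side. For a small $\alpha>0$, it follows that
\[
 \frac{d\mathcal F}{dt}+\alpha\kappa^2\mathcal F+\frac\mu4\|\nabla z\|_2^2\le e^{-t}+C\big(\kappa^{-2}A_1^2+\kappa^3S^2\big).
\]
Multiply by $e^{\alpha\kappa^2t}$ and integrate. Since $\mathcal F\lesssim1$ and $\alpha\kappa^2\le1/2$, we obtain~\eqref{eq:high}.
\end{proof}

\subsection{Nonlinear estimates}\label{sec:nonlinear}
We use Proposition~\ref{prop:high} twice: first with a fixed $\kappa$, and then with $\kappa$ depending on the time of observation.

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
Let $\kappa\le\kappa_1$ and write $\jt t=1+\kappa^2t$. Proposition~\ref{prop:low} and~\eqref{eq:Gbound} give
\begin{equation}\label{eq:WA}
\begin{aligned}
 \|W(t)\|_2&\lesssim\kappa^{3/2}\jt t^{-3/4}+\kappa^{5/2}\int_0^t\jt{t-s}^{-5/4}f_0(s)\,ds,\\
 A(t)&\lesssim\kappa^3\jt t^{-3/2}+\kappa^4\int_0^t\jt{t-s}^{-2}f_0(s)\,ds.
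\end{aligned}
\end{equation}
Consider the continuous function
\[
 X(t)=\jt t^{3/4}\|W(t)\|_2+\kappa^{-1}\jt t^{3/2}A(t).
\]
It satisfies $X(0)\lesssim\kappa^{3/2}$. Suppose that $X\le1$ on $[0,T]$ for some $T<T_*$. Since $A_1\le\kappa A$, we then have $\kappa^{-2}A_1^2+\kappa^3S^2\lesssim\kappa^2\jt t^{-3}$ on $[0,T]$. Proposition~\ref{prop:high} yields
\begin{equation}\label{eq:boot}
 \cE(t)+\int_0^te^{-\alpha\kappa^2(t-s)}\|\nabla z\|_2^2\,ds\lesssim\jt t^{-3}\qquad(t\le T).
\end{equation}
Let $J\subset[0,T]$ be an interval of length at most $\kappa^{-2}$ with right endpoint $t$. By~\eqref{eq:c1}, \eqref{eq:boot}, and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:window}
 \int_Jf_0\lesssim\int_Jf\lesssim\kappa^{-2}\jt t^{-3/2}.
\end{equation}
Summing over such intervals, we find for $\theta\in\{5/4,2\}$ that
\[
 \int_0^t\jt{t-s}^{-\theta}f_0(s)\,ds\lesssim\kappa^{-2}\jt t^{-\min(\theta,3/2)}.
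\]
Inserting this into~\eqref{eq:WA} gives $X\le C\kappa^{1/2}$ on $[0,T]$.

Now fix $\kappa=\kappa_0(K,d_*)$ so small that $X(0)\le1/2$ and $C\kappa_0^{1/2}\le1/2$. By continuity, $X\le1$ on all of $[0,T_*)$. Hence~\eqref{eq:boot} and~\eqref{eq:window} hold on that interval. The theorem follows from $E\lesssim\cE+\|W\|_2^2$ and $|V_i|+|\omega_i|\lesssim A+\cE^{1/2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apart}]
There is nothing to prove if $N=1$. Otherwise, as long as $d\ge d_*$, Theorem~\ref{thm:decay} and the energy inequality give
\[
 |d(t)-d(0)|\le C\int_0^\infty\min\big(E_0^{1/2},s^{-3/2}\big)\,ds\le C_1E_0^{1/6}.
\]
So $d$ cannot reach $d_*$. For (b) take $d_*=1$, and for (c) take $d_*=d(0)/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
Now $T_*=\infty$, and constants may depend on the solution. By Theorem~\ref{thm:decay}, the $h_i$ are bounded. The function $f_0$ does not depend on $\kappa$, and~\eqref{eq:window} with $\kappa=\kappa_0$ shows that $\int_t^{t+1}f_0\lesssim(t+1)^{-3/2}$. Splitting the integral in~\eqref{eq:Duhamel} at $t/2$, we obtain
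\begin{equation}\label{eq:Uerr}
 |\hat U(\xi,t)-\hat G(\xi,t)\hat U_0(\xi)|\lesssim|\xi|e^{-\mu|\xi|^2t/4}+|\xi|^{-1}t^{-3/2}\qquad(|\xi|\le\kappa_1,\ t\ge2).
\end{equation}
Therefore, uniformly in $\kappa\le\kappa_1$,
\[
 S(t)\lesssim t^{-3/2},\qquad A_1(t)\lesssim t^{-2}+\kappa^3t^{-3/2}\qquad(t\ge2).
\]

Let $T$ be large and choose $\kappa=T^{-1/5}$. Then $A_1\lesssim T^{-2}$ on $[T/2,T]$. On $[0,T/2]$ we only use $\kappa^{-2}A_1^2+\kappa^3S^2\lesssim1$. By~\eqref{eq:c2}, the quantity $|V_i-v(h_i)|^2+|\omega_i|^2$ is bounded by a constant times the right-hand side of~\eqref{eq:high}. Both are continuous in $t$, so this holds at every time. At $t=T$ it gives
\begin{equation}\label{eq:slip}
\begin{aligned}
 |V_i(T)-v(h_i(T),T)|^2+|\omega_i(T)|^2&\lesssim Te^{-\alpha T^{3/5}/2}+\kappa^{-4}T^{-4}+\kappa T^{-3}\\
 &\lesssim T^{-16/5}.
\end{aligned}
\end{equation}
Moreover, $|v(h_i(T),T)-v(0,T)|\lesssim A_1(T)\lesssim T^{-2}$. This proves the bounds for $\omega_i$ and $V_i-V_j$.

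It remains to compute $v(0,T)$. By~\eqref{eq:Uerr}, it equals the momentum component of
\[
 \frac1{(2\pi)^3}\int_{|\xi|\le\kappa}\hat G(\xi,T)\hat U_0(\xi)\,d\xi,
\]
up to an error $O(T^{-2}+\kappa^2T^{-3/2})=O(T^{-19/10})$. We replace $\hat U_0(\xi)$ by $\hat U_0(0)=(\int q_0,P)$. By continuity and~\eqref{eq:Gbound}, this costs $o(T^{-3/2})$. Under the moment condition, $\hat U_0$ is H\"older continuous with exponent $1/5$, and the cost is $O(T^{-8/5})$.

The contribution of $\int q_0$ to the momentum is odd in $\xi$ and integrates to zero. The spherical mean of $\xi\otimes\xi/|\xi|^2$ is $I_3/3$. By~\eqref{eq:G}, the contribution of $P$ is therefore
\[
 \frac{P}{2\pi^2}\int_0^\kappa k^2\Big[\frac23e^{-\mu k^2T}+\frac13e^{-\nu k^2T/2}\big(\cos(ckT)+O(k+k^3T)\big)\Big]dk.
\]
The $O$-term contributes $O(T^{-2})$. In the other two terms, we may extend the integral to $(0,\infty)$ with an error smaller than any power of $1/T$. The acoustic term is then exponentially small, since
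\[
 \int_0^\infty k^2e^{-\nu k^2T/2}\cos(ckT)\,dk=\sqrt{\frac\pi2}\,(\nu T)^{-3/2}\Big(1-\frac{c^2T}\nu\Big)e^{-c^2T/(2\nu)}.
\]
The remaining term equals $\frac23(4\pi\mu T)^{-3/2}P$. Together with~\eqref{eq:slip}, this proves the theorem.
\end{proof}

\subsection{Existence of admissible solutions}\label{sec:exist}
We first construct a weak solution by the Lions--Feireisl method~\cite{Lions,FNP}. We then restart it whenever its energy defect becomes too large. Solutions with a small energy defect were obtained in a related way for the Euler system in~\cite{FJL}.

\begin{lem}\label{lem:weak}
For all finite-energy data, \eqref{eq:system} has a weak solution.
\end{lem}

\begin{proof}
We use Feireisl's theorem~\cite[Theorem~4.1 and Lemma~3.2]{F03}; see also the formulation in~\cite[Section~2.1]{FRZ}. For a ball $\Omega$ containing the bodies and for $T<\infty$, it provides a solution on $\Omega\times[0,T)$ that satisfies (i)--(iv) there, has $u\in L^2(0,T;H_0^1(\Omega))$, and conserves mass. (The energy in~\cite{F03} differs from ours by a conserved quantity.)

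Let $(\rho^j,u^j,h_i^j,Q_i^j)$ be such a solution for the restricted data, with $\Omega=\{|x|<j\}$ and $T=j$. Extend it by $(\rho^j,u^j)=(1,0)$ outside $\Omega$. Its energy and its total dissipation are at most $E_0$. Along a subsequence, locally in time,
\begin{itemize}
\item $h_i^j$ and $Q_i^j$ converge uniformly;
\item $u^j\rightharpoonup u$ in $L^2H^1$;
\item $\rho^j\to\rho$ in $C_{\rm weak}L^\gamma_{\rm loc}$, and $\rho^ju^j\rightharpoonup\rho u$.
\end{itemize}
The limit satisfies~\eqref{eq:ext} and the continuity equation, and $\rho^j\to\rho$ strongly on the bodies.

Let $\beta_k=k\beta(\cdot/k)$, with $\beta$ as in Lemma~\ref{lem:cross}. A bar will denote a weak limit as $j\to\infty$. On any cylinder compactly contained in the limiting fluid region, $(\rho^j,u^j)$ is a renormalized solution of the Navier--Stokes equations for large $j$. The interior compactness theory~\cite{FNP}, \cite[Chapters~5 and~6]{F04} applies on such cylinders. It shows that $\rho^ju^j\otimes u^j\rightharpoonup\rho u\otimes u$, that $p(\rho^j)$ is locally equi-integrable, and, by the effective viscous flux identity, that
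\begin{equation}\label{eq:flux}
 X_k\coloneqq\overline{\beta_k(\rho^j)\dv u^j}-\overline{\beta_k(\rho^j)}\dv u\ \ge\ \frac a\nu\,\overline{|\beta_k(\rho^j)-\beta_k(\rho)|^{\gamma+1}}.
\end{equation}
Both sides vanish on the bodies, so~\eqref{eq:flux} holds a.e.\ in space-time. For a bounded set $O$ in space-time,
\[
 \int_OX_k=\lim_j\int_O(\beta_k(\rho^j)-\beta_k(\rho))\dv(u^j-u).
\]
By H\"older's inequality and~\eqref{eq:flux}, it follows that
\begin{equation}\label{eq:osc}
 \sup_k\limsup_j\|\beta_k(\rho^j)-\beta_k(\rho)\|_{L^{\gamma+1}(O)}<\infty.
\end{equation}
This bound on the oscillation defect implies that the limit satisfies (ii)~\cite[Chapter~6]{F04}. In turn, (ii) implies $\rho\in C([0,\infty);L^1_{\rm loc})$~\cite[Chapter~6]{NS}.

Let $\ell_k(s)=s\int_1^s\beta_k(y)y^{-2}\,dy$; by approximation, (ii) holds for this function. The difference $Z_k=\overline{\ell_k(\rho^j)}-\ell_k(\rho)$ vanishes at $t=0$ and satisfies
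\[
 \partial_tZ_k+\dv(Z_ku)=-X_k+\big(\beta_k(\rho)-\overline{\beta_k(\rho^j)}\big)\dv u.
\]
As $k\to\infty$, the last parenthesis tends to zero in $L^1(O)$, and hence in $L^2(O)$ by~\eqref{eq:osc}. So $Z=\overline{\rho^j\log\rho^j}-\rho\log\rho$ satisfies $\partial_tZ+\dv(Zu)\le0$ with zero initial value. Furthermore,
\[
 0\le Z\le\overline{\rho^j\log\rho^j-\rho^j+1},
\]
and the right-hand side is bounded in $L^1\cap L^{6/5}$ by the energy. Thus $Z$ and $Zu$ are integrable in space, and integration over $\R^3$ gives $Z=0$. By strict convexity, $\rho^j\to\rho$ in $L^1_{\rm loc}$.

A test function allowed in (iii) for the limiting motion is allowed for the $j$-th motion when $j$ is large. The stresses are symmetric, so they meet only its symmetric gradient, which is supported away from the bodies. They are bounded in $L^2(0,T;L^1_{\rm loc})$, so nothing concentrates at $t=0$. We can therefore pass to the limit in (iii). Finally, (iv) follows by lower semicontinuity.
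\end{proof}

\begin{lem}\label{lem:cont}
A weak solution can be modified on a null set of times so that, on $[0,T_c)$, the functions $V_i,\omega_i$ are continuous, $m$ is weakly continuous in $L^{2\gamma/(\gamma+1)}_{\rm loc}$ with $m(0)=m_0$, and $E$ is lower semicontinuous. The state at each time $t<T_c$ is then a set of finite-energy data.
\end{lem}

\begin{proof}
Fix $t_0<T_c$. Off a null set of times, $m(t)$ is bounded in $L^{2\gamma/(\gamma+1)}_{\rm loc}$ and $V_i,\omega_i$ are bounded. On each $B_i(t_0)$, any weak limit point of $m(t)$ as $t\to t_0$ equals $\rho(t_0)$ times a rigid field. The bodies are disjoint, so such a limit point is determined by its integrals against those $\phi\in C_c^\infty$ that are rigid near each $B_i(t_0)$. For these $\phi$, (iii) shows that $\int m\cdot\phi$ is continuous near $t_0$, with the prescribed value if $t_0=0$.

The limit point is therefore unique. This gives the continuity of $m$, $V_i$, and $\omega_i$. The other assertions follow from the weak lower semicontinuity of $E=\int\big(|m|^2/(2\rho)+H(1+q)\big)$.
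\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Let $t_0=0$. Given finite-energy data at time $t_k$, use Lemma~\ref{lem:weak} to continue them to $[t_k,\infty)$. Before the first contact of this continuation, define
\[
 \eta(t)=E(t_k)-E(t)-\int_{t_k}^t\fa(u,u)\,ds.
\]
By (iv) and Lemma~\ref{lem:cont}, $\eta$ is nonnegative and upper semicontinuous, and $\eta(t_k)=0$. If $\eta(t)<e^{-t}$ at all times before the first contact, we keep this continuation and stop. Otherwise there is a first time $t_{k+1}>t_k$, before any contact, at which $\eta(t_{k+1})\ge e^{-t_{k+1}}$. We then keep the solution on $[t_k,t_{k+1})$ and repeat the construction from its state at $t_{k+1}$.

The function $E+\eta+\int_0^t\fa(u,u)\,ds$ is constant on each $[t_k,t_{k+1})$ and drops by at least $e^{-t_{k+1}}$ at $t_{k+1}$. Hence $\sum_{k\ge1}e^{-t_k}\le E_0$. So either the process stops or $t_k\to\infty$. At the junctions, $\rho$ is strongly continuous and $m$ is weakly continuous, so the pieces join to form a weak solution on $[0,\infty)$. It satisfies~\eqref{eq:adm} with $0\le\eta\le e^{-t}$.
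\end{proof}

\end{document}
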